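\documentclass{amsart}
\usepackage{amsmath,amssymb,tikz,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{defn}{Definition}

\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\mc{\mathcal}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Ex}{E}
\DeclareMathOperator{\Prob}{P}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}

\title{Random 3-manifolds of growing genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dunfield--Thurston 3-manifolds defined by a random word of length $\ell$ in the Lickorish twists of a genus $g$ surface, where $\ell$ and $g$ grow together. With high probability the Heegaard splitting has Hempel distance at most $1$ when $\ell\le g^2/8$, and has distance of order $\ell/g^2$ when $\ell/g^2$ is large. In the second range the word has translation length of order $\ell/g^2$ on the curve graph, and its mapping torus has volume of order $\ell$. All constants are independent of the genus.
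\end{abstract}

\maketitle

\section{Introduction}

This paper is about random 3-manifolds built from a surface $\Sigma$ of large genus $g$. Here $\Sigma$ is closed and oriented, and a \emph{curve} is an isotopy class of essential simple closed curves. The \emph{curve graph} has a vertex for each curve and an edge for each disjoint pair; we write $d$ for its metric. If $H$ is a handlebody with boundary $\Sigma$, its \emph{disk set} $\mc D(H)$ consists of the curves that bound disks in $H$. The \emph{distance} of a Heegaard splitting $H\cup_\Sigma H'$ is $d(\mc D(H),\mc D(H'))$ \cite{Hempel}, and the \emph{translation length} of a mapping class $w$ is
\[\tau(w)=\lim_{k\to\infty}d(\alpha,w^k\alpha)/k .\]
A splitting of distance at least $2$ is called \emph{strongly irreducible}. We refer to \cite{FM} for the mapping class group $\Mod(\Sigma)$.

Dunfield and Thurston \cite{DT} defined a random 3-manifold by gluing two handlebodies along a random word of length $\ell$ in generators of $\Mod(\Sigma)$. They conjectured that as $\ell\to\infty$ the manifold is hyperbolic, with volume linear in $\ell$. Maher \cite{Maher} proved that the distance and the translation length grow linearly, which gives hyperbolicity, and Lubotzky, Maher and Wu \cite{LMW} obtained exponential error bounds. Viaggi \cite{Viaggi} proved that the volume divided by $\ell$ converges almost surely to a positive constant, and that mapping tori have the same constant. Recently Fujiwara and Tanaka \cite{FT} gave lower bounds for the drift in the curve graph which are uniform as the generating set varies.

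In all of these results the surface is fixed. Dunfield and Thurston themselves name this as the drawback of the model \cite[\S2.10]{DT}, and Rivin \cite{Rivin} conjectured from experiments that the volume growth rate has a finite limit as $g\to\infty$. The known proofs do not say how long the word must be, as a function of $g$, before the generic behavior begins, or how fast distance and volume grow afterwards. We determine the order of the threshold for large distance, and of both growth rates, for the Lickorish generators.

Write $\Sigma_{g,1}$ as a boundary connected sum of a row of $g$ one-holed tori, called \emph{handles}, and obtain $\Sigma$ by capping it with a disk. Let $a_i,b_i$ be curves in the $i$th handle that meet once. Let $c_i$ be the standard band sum of $a_i$ and $a_{i+1}$, which meets $b_i$ and $b_{i+1}$ once each. No other pairs of these curves meet. The Dehn twists about them are the \emph{Lickorish twists}, and we set
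\[S=\{1\}\cup\{T_{a_i}^{\pm1},T_{b_i}^{\pm1}:i\le g\}\cup\{T_{c_i}^{\pm1}:i<g\},\qquad |S|=6g-1.\]
Let $w=w_\ell=s_1s_2\cdots s_\ell$, where the letters $s_j$ are independent and uniform in $S$. Let $H_0$ be the handlebody in which the $a_i$ bound disks. We write
\[M_{\ell,g}=H_0\cup_\Sigma wH_0\]
for the random Heegaard splitting, $d_{\ell,g}$ for its distance, and $W_{\ell,g}$ for the mapping torus of $w$.

Throughout, $c$ and $C$ are positive constants that may change from line to line. They never depend on $g$ or $\ell$. Our first result is proved in Section \ref{sec:heegaard}.

\begin{theorem}\label{thm:distance}
There are absolute constants $c,C,g_0$ such that for $g\ge g_0$:
\begin{enumerate}
\item If $\ell\le g^2/8$, then $d_{\ell,g}\le1$ with probability at least $1-e^{1-g}$.
\item If $\ell\ge Cg^2$, then with probability at least $1-e^{-c\ell/g^2}$,
\[c\,\ell/g^2\le d_{\ell,g}\le C\,\ell/g^2 .\]
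\end{enumerate}
\end{theorem}

Thus the threshold for strong irreducibility has order $g^2$. Distance at least $3$ implies hyperbolicity, by \cite{Hempel} and geometrization, and distance greater than $2g$ implies that the Heegaard genus is exactly $g$ \cite{ST}. So, with probability tending to $1$, the manifold $M_{\ell,g}$ is hyperbolic if $\ell/g^2\to\infty$ and has Heegaard genus $g$ if $\ell/g^3\to\infty$. We do not claim that these last two ranges are optimal. The picture below shows the regimes.

\begin{center}
\begin{tikzpicture}
\draw[->] (0,0)--(11,0) node[right] {$\ell$};
\draw[line width=6,gray,opacity=.25] (0,0)--(3.5,0);
\draw[line width=6,gray,opacity=.55] (3.5,0)--(7.5,0);
\draw[line width=6,gray,opacity=.85] (7.5,0)--(10.8,0);
\draw (3.5,.2)--(3.5,-.2) node[below] {$g^2$};
\draw (7.5,.2)--(7.5,-.2) node[below] {$g^3$};
\node at (1.7,.5) {distance $\le1$};
\node at (5.5,.9) {distance $\asymp\ell/g^2$,};
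\node at (5.5,.5) {hyperbolic};
\node at (9.2,.5) {also genus $=g$};
\end{tikzpicture}
\end{center}

In Section \ref{sec:tori} we turn to mapping tori.

\begin{theorem}\label{thm:tori}
There are absolute constants $c,C,g_0$ such that for $g\ge g_0$:
\begin{enumerate}
\item If $\ell\ge Cg^2$, then with probability at least $1-e^{-c\ell/g^2}$ the class $w$ is pseudo-Anosov and $c\,\ell/g^2\le\tau(w)\le C\,\ell/g^2$.
\item For each $\eps>0$ there are $c_\eps,C_\eps>0$, depending only on $\eps$, such that if $\ell\ge C_\eps g^2$, then with probability at least $1-\eps$ the manifold $W_{\ell,g}$ is hyperbolic and $c_\eps\ell\le\vol(W_{\ell,g})\le C\ell$.
\end{enumerate}
\end{theorem}

Let $v_g>0$ be the common limit of $\vol(M_{\ell,g})/\ell$ and $\vol(W_{\ell,g})/\ell$ given by \cite[Theorem 1]{Viaggi}. Taking $\eps=1/2$ and letting $\ell\to\infty$ gives the following.

\begin{cor}
There are absolute constants $c,C>0$ with $c\le v_g\le C$ for all $g\ge2$.
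\end{cor}

The upper bound is elementary, and the content is the lower bound. We do not prove that $v_g$ converges, as Rivin's conjecture predicts.

\subsection{Outline}
A letter enlarges the support of a curve by at most one handle, and only two of the $6g-1$ letters do so. This gives the upper bounds on distance. For the lower bounds we look for places where the word twists many times about one curve.

\begin{defn}
Fix an integer $N\ge1$. A \textbf{test string} is a run of $N|S|$ consecutive letters of $w$. It is \textbf{$i$-quiet} if it contains no letter $T_{b_i}^{\pm1}$ and at least $N$ letters $T_{a_i}^{\pm1}$. Its \textbf{$i$th curve} is $w'a_i$, where $w'$ is the product of the letters before it.
\end{defn}

The twisting in a quiet string is unlikely to be undone by the rest of the word, but it is seen only by curves that intersect the twisting curve. We find such intersections using homomorphisms from $\pi_1\Sigma$ to finite groups, which equidistribute after $Cg^2$ letters (Section \ref{sec:dist}). Homology modulo $p$ is enough for a single curve. For a whole disk set we use a second moment count of $\mathrm{SL}_2(\F_{2^\nu})$ quotients, which is the main new step. For volume, we show that most quiet strings produce short geodesics.

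Varying the exponent of one twist, with few exceptional values, goes back to Long and Morton \cite{LM} and Fathi \cite{Fathi}. Resampling a small part of a random word is the idea behind Gou\"ezel's pivotal times \cite{Gouezel}. Feller, Sisto and Viaggi \cite{FSV} used Dehn filling to find short curves in random 3-manifolds of fixed genus.

\section{Preliminaries}

Two curves \emph{cross} if they have positive geometric intersection number, and otherwise they \emph{miss} each other. A set of curves crosses $\gamma$ if all of its members do. When $\alpha$ and $\beta$ cross $\gamma$, let $d_\gamma(\alpha,\beta)$ be the diameter of the union of their projections to the annulus about $\gamma$ \cite{MM}. It satisfies the triangle inequality.

\begin{fact}\label{fact:proj}
There is a constant $B\ge1$, independent of $g$, such that the following hold whenever $\alpha$ and $\beta$ cross $\gamma$.
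\begin{enumerate}
\item If $\alpha$ misses $\beta$, then $d_\gamma(\alpha,\beta)\le B$.
\item $d_\gamma(\alpha,T_\gamma^k\alpha)\ge|k|-B$.
\item If $\alpha$ crosses $\beta$ and $d_\gamma(\alpha,\beta)>B$, then $d_\beta(\alpha,\gamma)\le B$.
\item If $d_\gamma(\alpha,\beta)>B$, then every geodesic from $\alpha$ to $\beta$ has a vertex that misses $\gamma$.
\item If $\mc D(H)$ crosses $\gamma$ and $\alpha,\beta\in\mc D(H)$, then $d_\gamma(\alpha,\beta)\le B$.
\end{enumerate}
\end{fact}

Parts (1) and (2) are in \cite[\S2]{MM}. Part (3) is Behrstock's inequality \cite{Behrstock}, with the uniform constant due to Leininger (see \cite{Mangahas}). Part (4) is the bounded geodesic image theorem \cite{MM}, with the uniform constant due to Webb \cite{Webb}. Part (5) is a theorem of Masur and Schleimer \cite[Theorem 10.1]{MS}.

As $g\to\infty$, the numbers of letters $T_{a_i}^{\pm1}$ and $T_{b_i}^{\pm1}$ in a test string converge to independent Poisson variables of mean $2N$. Hence a test string is $i$-quiet with probability at least some $\theta=\theta(N)>0$, for all $i$ and $g$.

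\begin{lemma}\label{lem:twist}
Condition on all of $w$ except the signs of the letters $T_{a_i}^{\pm1}$ in one $i$-quiet test string, and let $\gamma$ be its $i$th curve. Let $k$ be the sum of these signs. Then each prefix of $w$ containing the string has the form $T_\gamma^kw^0$, with $w^0$ determined by the conditioning, and $k$ takes each value with probability at most $N^{-1/2}$. If $\alpha,\beta$ are determined by the conditioning and cross $\gamma$, then
\[\Prob\big(d_\gamma(\alpha,T_\gamma^k\beta)\le10B\big)\le22B/\sqrt N.\]
\end{lemma}

\begin{proof}
Every letter of the string commutes with $T_{a_i}$, and $w'T_{a_i}^k=T_\gamma^kw'$. The exponent $k$ is a sum of at least $N$ independent signs, which gives the bound on its atoms. If $k$ and $k'$ both satisfy the inequality, then $|k-k'|\le21B$ by the triangle inequality and Fact \ref{fact:proj}(2).
\end{proof}

We will often use that $w$ and $w^{-1}$ have the same law.

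\section{Distribution of the finite quotients}\label{sec:dist}

Fix a finite group $Q$. The group $\pi_1\Sigma_{n,1}$, based on the boundary, is free on standard generators $x_i,y_i$ freely homotopic to $a_i,b_i$. We orient them so that each product $x_ix_{i+1}\cdots x_j$ is freely homotopic to a simple curve. A homomorphism $\rho$ to $Q$ is then a \emph{tuple} $u\in(Q^2)^n$ with entries $(\rho(x_i),\rho(y_i))$. We write $\langle u\rangle$ for its image and $uv$ for concatenation, and we write $u\sim v$ if the tuples lie in one orbit of $\Mod(\Sigma_{n,1})$.

The Lickorish twists supported in an interval $I$ of handles generate the mapping class group of that subsurface \cite[\S4.4]{FM}. They change only the entries in $I$, by formulas that do not depend on the position of $I$. In particular concatenation respects $\sim$.

Call a tuple \emph{flat} if all of its entries have the form $(q,1)$. The next lemma collects the stabilization moves of Livingston \cite{Livingston} and Dunfield and Thurston \cite[\S6]{DT}. We give the proof since we need it for surfaces with boundary.

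\begin{lemma}\label{lem:moves}
Let $u$ be a tuple.
\begin{enumerate}
\item $u\,(q,1)\sim(q,1)\,u$, and $u\,(q,1)\sim u\,(hq,1)$ for every $h\in\langle u\rangle$.
\item If $u$ is long enough in terms of $Q$, then $u\sim u'\,(1,1)$ for some $u'$.
\item There is $\bar u$ with $\langle\bar u\rangle=\langle u\rangle$ such that $u\bar u$ is equivalent to a flat tuple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Two boundary summands can be exchanged at the cost of conjugating the first by the boundary value of the second, and $(q,1)$ has trivial boundary value. For the other move, cut along the curve $b$ of the last handle and slide one of the two holes around a loop in the other handles. Modulo the normal closure of $b$, this multiplies the generator $x$ of the last handle by that loop and fixes the other generators.

(2) If the length $n$ exceeds $|Q|$, then $\rho(x_i\cdots x_j)=1$ for some $i\le j$. Some mapping class takes this nonseparating curve to $b_n$, so $u\sim u''(q,1)$. Repeating, we split off more than $\log_2|Q|$ entries $(q_j,1)$. One of the $q_j$ lies in the group generated by the others, and (1) moves that entry to the end and makes it trivial.

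(3) View $\Sigma_{2n,1}$ as the boundary of the handlebody $\Sigma_{n,1}\times[0,1]$ with a disk removed. Composing $\rho$ with the projection to $\Sigma_{n,1}$ gives a tuple $u\bar u$. It kills a complete system of meridians, and some mapping class takes this system to $b_1,\dots,b_{2n}$.
\end{proof}

Say that two tuples have the same \emph{class} $[u]$ if they become equivalent after appending entries $(1,1)$. By (1), the classes form a monoid. For $K\le Q$ let $\mc G_K$ be the set of classes with $\langle u\rangle=K$, which is finite by (2). By (1), all flat tuples with image $K$ have the same class $e_K$, and this class is central and is an identity for $\mc G_K$. By (3), $\mc G_K$ is a group.

By (2), for large $n$ appending $(1,1)$ maps the orbits of length $n$ onto those of length $n+1$. These maps are therefore eventually bijections. So two sufficiently long tuples of equal length are equivalent exactly when they have the same class.

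For an interval $I$ of handles, let $E_I$ be the orthogonal projection of $L^2((Q^2)^g)$ onto the functions invariant under the twists supported in $I$. As a Markov operator, it resamples the entries in $I$ uniformly from their orbit.

\begin{lemma}\label{lem:angle}
There is $L=L(Q)$ such that for all consecutive intervals $I,J,J'$ with $|J|\ge L$,
\[\|E_{I\cup J}E_{J\cup J'}-E_{I\cup J\cup J'}\|\le1/4 .\]
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $L\to\infty$ and is uniform in the intervals. Let $v$ be a uniform tuple of length at least $L$ with entries in $K^2$. Then $e_K[v]$ is the position of a random walk on $\mc G_K$ whose steps generate the group and include the identity. Also $\langle v\rangle=K$ with probability $1-o(1)$. Hence $\Prob([v]=\sigma)=1/|\mc G_K|+o(1)$ for each $\sigma\in\mc G_K$.

Consider the tuples $uv$ of a given class $\sigma\in\mc G_K$, where $u$ and $v$ have fixed lengths and $v$ has length at least $L$. For each $u$ with entries in $K^2$ there is exactly one $\sigma'\in\mc G_K$ with $[u]\sigma'=\sigma$. So the uniform measure on this orbit is within $o(1)$ in total variation of the following law:
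\begin{equation}\label{eq:law}
\text{$u$ is uniform with entries in $K^2$, and given $u$, $v$ is uniform of class $\sigma'$.}
\end{equation}
The same holds with $u$ written to the right of $v$.

Now take any tuple $uvz$ on $I,J,J'$, with image $K$, and resample $uv$, $vz$, $uv$, $vz$ in turn. Up to errors $o(1)$, the following happens. After the first step $\langle v\rangle=\langle uv\rangle$, so $\langle vz\rangle=K$. After the second, $\langle v\rangle=K$. After the third, $u$ is uniform with entries in $K^2$, and still $\langle v\rangle=K$. After the fourth, the pair $(u,vz)$ has the law \eqref{eq:law}, so $uvz$ is uniform in its orbit.

Let $Y$ be the operator in the statement. We have shown that
\[YY^*Y=(E_{I\cup J}E_{J\cup J'})^2-E_{I\cup J\cup J'}\]
has norm $o(1)$ on $L^\infty$. Its norm on $L^1$ is at most $2$. By interpolation its norm on $L^2$, which is $\|Y\|^3$, is $o(1)$.
\end{proof}

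Let $A$ be the operator that averages over $S$, and let $E$ be the projection for the interval of all $g$ handles. We pass from Lemma \ref{lem:angle} to a spectral gap by the martingale method, in the form used by Nachtergaele \cite{Nachtergaele}.

\begin{lemma}\label{lem:gap}
There is $c_Q>0$ such that $\|A-E\|\le e^{-c_Q/g}$ for all $g$.
\end{lemma}

\begin{proof}
For each $g$ the norm is less than $1$, so we may assume $g\ge2L$. Divide the handles into consecutive intervals $I_1,\dots,I_m$ with lengths in $[L,2L)$, and put $I_0=\emptyset$. Let $P_j=E_{I_0\cup\dots\cup I_j}$, and for $0\le j<m$ let $E_j=E_{I_j\cup I_{j+1}}$ and $\Delta_j=P_j-P_{j+1}$. The $\Delta_j$ are mutually orthogonal projections with sum $1-E$.

For $j\ge1$ the operator $\Delta_jE_j=P_jE_j-P_{j+1}$ has norm at most $1/4$. It equals $\Delta_jE_j(P_{j-1}-P_{j+1})$, because $E_j$ commutes with $P_{j-1}$. Also $\Delta_0E_0=0$. Therefore, with $\Delta_{-1}=0$,
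\[\|\Delta_jf\|\le\|f-E_jf\|+\tfrac14\|\Delta_{j-1}f\|+\tfrac14\|\Delta_jf\|.\]
Taking Euclidean norms in $j$ gives $\|f-Ef\|^2\le4\sum_j\|f-E_jf\|^2$.

Each $E_j$ acts on at most $4L$ entries. So $\|f-E_jf\|^2\le C_Q\sum\|f-Tf\|^2$, where the sum is over the Lickorish twists $T$ supported in $I_j\cup I_{j+1}$. Each twist occurs for at most two values of $j$, and thus
\[\|f-Ef\|^2\le8C_Q\sum_T\|f-Tf\|^2=8C_Q|S|\,\langle(1-A)f,f\rangle .\]
Finally $A\ge-1+2/|S|$, since $1\in S$.
\end{proof}

An orbit has at most $|Q|^{2g}$ points, which gives the following.

\begin{cor}\label{cor:equi}
There is $C=C(Q)$ such that if $\ell\ge Cg^2$ and $u,v$ lie in an orbit $O$, then $\big|\,|O|\Prob(w_\ell u=v)-1\big|\le e^{-g}$.
\end{cor}

\section{Heegaard distance}\label{sec:heegaard}

\subsection{Part 1 of Theorem \ref{thm:distance}: when $\ell\le g^2/8$}
We follow the support of a curve, as Gadre and Tsai \cite{GT} do for explicit maps. A \emph{sweep} is a subsequence of $w$ of the form $T_{c_{g-1}}^{\pm1},\dots,T_{c_2}^{\pm1},T_{c_1}^{\pm1}$.

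\begin{lemma}\label{lem:upper}
Let $\ell\ge1$ and $r=\lceil8\ell/g^2\rceil$. With probability at least $1-e^{-r(g-1)}$, every prefix $w'$ of $w$ satisfies $d(a_1,w'a_1)\le2r$, and if $r=1$ then $wa_1$ misses $a_g$.
\end{lemma}

\begin{proof}
A curve in the first $k$ handles stays there under every letter except $T_{c_k}^{\pm1}$, which takes it into the first $k+1$ handles. So if a string $u$ has no sweep, then $ua_1$ misses $a_g$, and $d(a_1,ua_1)\le2$.

Suppose $w$ does not contain $r$ sweeps one after another. Reading a prefix from the left and cutting whenever a sweep is completed, we write it as at most $r$ strings without sweeps, separated by letters $T_{c_1}^{\pm1}$. These letters fix $a_1$, so the conclusions hold. With $n=r(g-1)$, the probability of $r$ successive sweeps is at most
\[\binom\ell n\Big(\frac2{|S|}\Big)^n\le\Big(\frac{e\ell}{rg^2}\Big)^n\le e^{-n}.\qedhere\]
\end{proof}

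Since $a_1,a_g\in\mc D(H_0)$, this proves Part 1. It also proves the upper bounds in Theorem \ref{thm:distance}(2) and Theorem \ref{thm:tori}(1).

\subsection{Part 2 of Theorem \ref{thm:distance}: when $\ell\ge Cg^2$}
We first show that a word of length $Cg^2$ carries a curve away from any given curve, and away from any given disk set.

\begin{lemma}\label{lem:fill}
For each $\eps>0$ there is $C$ such that for all curves $\alpha,\beta$ and all $\ell\ge Cg^2$, we have $\Prob(d(\alpha,w\beta)\le2)\le\eps$.
\end{lemma}

\begin{proof}
Fix a prime $p>2^{25}$ and choose $N$ with $44B/\sqrt N\le\eps/2$. Identify $H_1(\Sigma;\F_p)$ with the tuples for $Q=\Z/p$ by the intersection form. Its nonzero vectors form one orbit. By Lemma \ref{lem:gap} there is $s\le Cg$ with $\|A^s-E\|\le1/p$.

Divide the beginning of $w$ into $m$ rounds, each made of $s$ letters followed by a test string. Condition on the test strings. Let $n$ of them be $1$-quiet, with first curves $\gamma_1,\dots,\gamma_n$. A vector $v\ne0$ is orthogonal to $\gamma_j=w'a_1$ exactly when $w'^{-1}v\in a_1^\perp$.

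We use the standard estimate for walks on expanders \cite{AKS}. Let $\Pi$ be multiplication by the indicator of $a_1^\perp$, which has density less than $1/p$ in the orbit. The transition operator $R$ of $w'^{-1}v$ between two test strings is a product of permutations and at least one factor $A^s$. So $\|R-E\|\le1/p$ and $\|\Pi R\Pi\|\le2/p$. Hence $v$ is orthogonal to $k$ specified curves $\gamma_j$ with probability at most $p^g(2/p)^{k-1}$. The probability that some $v\neq0$ is orthogonal to at least $n/12$ of them is then at most
\[p^{2g}\cdot2^n\cdot p^g(2/p)^{n/12-1}\le p^{3g+1}2^{-n}.\]
Take $m$ to be a large constant times $g$, so that the rounds use at most $Cg^2$ letters. With probability at least $1-\eps/2$, we have $n\ge\theta m/2$ and there is no such $v$.

On this event \emph{every} curve $\delta$ misses fewer than $n/6$ of the $\gamma_j$. If $\delta$ is nonseparating, use $v=[\delta]$. If it separates, choose a nonzero class on each side; a curve that misses $\delta$ is orthogonal to one of the two.

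Call $j$ \emph{untwisted} if $\alpha$ and $w\beta$ cross $\gamma_j$ and $d_{\gamma_j}(\alpha,w\beta)\le10B$. By Lemma \ref{lem:twist} and Markov's inequality, with probability at least $1-\eps/2$ at most $n/2$ indices are untwisted.

Suppose both events hold and some curve $\delta$ misses $\alpha$ and $w\beta$. More than $n/2$ of the $\gamma_j$ cross all three curves. By Fact \ref{fact:proj}(1) each of these has $d_{\gamma_j}(\alpha,w\beta)\le2B$, so it is untwisted. This is a contradiction.
\end{proof}

For disk sets we use the following theorem of Dunfield and Thurston.

\begin{fact}[{\cite[\S\S6--7]{DT}}]\label{fact:DT}
Let $G$ be a nonabelian finite simple group with $H_2(G;\Z)=0$, and let $\mc E$ be the set of epimorphisms $\pi_1\Sigma\to G$ modulo $\Aut(G)$. For all large $g$, the permutation group induced by $\Mod(\Sigma)$ on $\mc E$ contains the alternating group. In particular it is $4$-transitive.
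\end{fact}

\begin{lemma}\label{lem:disk}
For each $\eps>0$ there are $C$ and $g_0$ such that the following holds for $g\ge g_0$ and $\ell\ge Cg^2$. For every handlebody $H$ and every nonseparating curve $\gamma$, the set $\mc D(wH)$ crosses $\gamma$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Let $G=\mathrm{SL}_2(\F_{2^\nu})$ with $\nu$ large, and put $n=2^\nu+1$. Then $G$ is simple, $H_2(G;\Z)=0$, and $|\Aut(G)|=\nu|G|$. If $u$ has order $n$, then $\langle u\rangle$ is the centralizer of each of its nontrivial elements. The proportion of elements of order $n$ is $\kappa=\varphi(n)/2n\ge1/(2\nu+2)$. Below, $o(1)$ refers to $g\to\infty$ with $\nu$ fixed, and is uniform in $H$, $\gamma$ and $\ell$.

Let $\mc E_H\subset\mc E$ be the set of points that extend over $H$, and let $q=|\mc E_H|/|\mc E|$. A long product of random commutators is nearly uniform on $G$, and a long random tuple generates $G$ with high probability. Hence $|\mc E|\sim|G|^{2g-2}/\nu$ and $|\mc E_H|\sim|G|^{g-1}/\nu$, so that
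\[q\to0\qquad\text{and}\qquad|\mc E|q^2\to1/\nu .\]
By Fact \ref{fact:DT} and Corollary \ref{cor:equi} for $Q=G^j$, any $j\le4$ distinct points of $\mc E$ all lie in $\mc E_{wH}=w\mc E_H$ with probability $(1+o(1))q^j$.

Fix a one-holed torus containing $\gamma$. Let $\mc Y\subset\mc E$ consist of the points that send $\gamma$ to an element of order $n$ and are surjective on the complement of the torus. By the same two observations, $|\mc Y|/|\mc E|\to\kappa$. Write $T=T_\gamma$. The map $T^k$ does not change a homomorphism $\rho$ on the complement of the torus, and it multiplies the value on a loop dual to $\gamma$ by $\rho(\gamma)^{\pm k}$. So $T$ preserves $\mc Y$, and each of its orbits in $\mc Y$ has exactly $n$ points.

Let $Z$ count the pairs $(x,k)$ with
\[x\in\mc E,\qquad1\le k\le\nu^3,\qquad T^kx\ne x,\qquad\{x,T^kx\}\subset\mc E_{wH},\]
and let $Z_0$ count those with $x\in\mc Y$. Then $\Ex(Z)\le\nu^2+o(1)$ and $\Ex(Z_0)\to\lambda:=\kappa\nu^2$. Since $2\nu^3<n$, the sets $\{x,T^kx\}$ with $x\in\mc Y$ and $1\le k\le\nu^3$ are distinct, and each meets at most $4\nu^3$ of the others. Therefore
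\[\Ex(Z_0^2)\le\Ex(Z_0)+(1+o(1))\big(4\nu^6|\mc Y|q^3+\nu^6|\mc Y|^2q^4\big)\to\lambda+\lambda^2,\]
and Chebyshev's inequality gives $\Prob(Z_0=0)\le1/\lambda+o(1)$.

We claim that if $Z_0>0$ and a disk of $wH$ misses $\gamma$, then $Z\ge n/\nu$. We may take the disk to be nonseparating, since a separating disk has a nonseparating one on the side away from $\gamma$. Cutting along it gives $\pi_1(wH)=F*\langle t\rangle$ with $\gamma\in F$. Slide one foot of the corresponding $1$-handle once around a parallel copy of $\gamma$. This defines a homeomorphism $\psi$ of $wH$ that fixes $\gamma$. It acts trivially on $F$ and, with suitable orientations, sends $t$ to $t\gamma$. Since $\psi$ preserves $\mc E_{wH}$ and commutes with $T$, it permutes the pairs counted by $Z$.

Take a pair $(x,k)$ counted by $Z_0$, represent $x$ by $\rho:\pi_1(wH)\to G$, and let $u=\rho(\gamma)$. Suppose that $h\in G$ conjugates $\rho\psi^i$ to $\rho\psi^j$, where $0\le i,j<n$. Then $h$ centralizes $\rho(F)$, which contains $u$, so $h\in\langle u\rangle$. Comparing the values on $t$ gives
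\[\rho(t)^{-1}h\rho(t)=u^{j-i}h\in\langle u\rangle .\]
If $h\neq1$, then $\rho(F)\subset\langle u\rangle$ and $\rho(t)$ normalizes $\langle u\rangle$. This is impossible because $\rho$ is onto a simple group. So $h=1$ and $i=j$. Thus the $\rho\psi^j$ lie in $n$ different conjugacy classes. They give at least $n/\nu$ points of $\mc E$, which proves the claim.

By the claim and Markov's inequality, some disk of $wH$ misses $\gamma$ with probability at most
\[\frac{2\nu+2}{\nu^2}+\frac{\nu^3}{2^\nu+1}+o(1).\]
Choose $\nu$ large, and then $g_0$ large.
\end{proof}

We now turn these two lemmas into linear growth. An \emph{end} is either a single curve or the disk set of a handlebody. A \emph{block} is a random string
\[U_1V_1U_2V_2U_3,\]
where each $U_i$ has a fixed length at least $C_0g^2$ and each $V_i$ consists of $N'$ test strings. Suppose that $w$ is a concatenation of $m$ blocks. In the $j$th block, let $\gamma_j$ and $\gamma_j'$ be the first curves of the earliest $1$-quiet test strings in $V_1$ and in $V_2$. If there is no such string, use the earliest test string instead.

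Block $j$ is \emph{good} for a pair of ends if $d(\gamma_j,\gamma'_j)\ge3$, both ends cross $\gamma_j$ and $\gamma_j'$, and
\[d_{\gamma_j}(\alpha,\beta)\ge8B,\qquad d_{\gamma'_j}(\alpha,\beta)\ge8B\]
for all $\alpha$ in one end and $\beta$ in the other. Otherwise it is \emph{bad}. Put $\eta=2^{-12}$.

\begin{lemma}\label{lem:blocks}
There are absolute constants $N,N',C_0,g_0$ such that the following holds for $g\ge g_0$. For all ends $X,Y$ and all $J\subset\{1,\dots,m\}$, the probability that every block in $J$ is bad for $(X,wY)$ is at most $\eta^{|J|}$.
\end{lemma}

\begin{proof}
Define two events for block $j$. Both require that $V_1$ and $V_2$ contain $1$-quiet test strings and that $d(\gamma_j,\gamma_j')\ge3$. In addition:
\begin{itemize}
\item $F_j$ requires that $X$ crosses $\gamma_j$ and $d_{\gamma_j}(\alpha,\gamma_j')\ge9B$ for all $\alpha\in X$;
\item $F_j'$ requires that $wY$ crosses $\gamma_j'$ and $d_{\gamma'_j}(\gamma_j,\beta)\ge9B$ for all $\beta\in wY$.
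\end{itemize}
The event $F_j$ depends only on blocks $1,\dots,j$. Translating by the inverse of the product of the earlier blocks shows that $F_j'$ depends only on blocks $j,\dots,m$.

We claim that the constants can be chosen so that $F_j$ fails with probability at most $\eta^2/4$, given the earlier blocks. Once $X$ and $\gamma_j'$ cross $\gamma_j$, Fact \ref{fact:proj}(5) shows that it is enough to have $d_{\gamma_j}(\alpha,\gamma_j')>10B$ for one fixed $\alpha\in X$. By Lemma \ref{lem:twist} this is likely if $N$ is large. Next choose $N'$ so that quiet strings are likely to exist. Finally condition on $V_1$ and $V_2$. If $C_0$ and $g_0$ are large, Lemma \ref{lem:fill} or \ref{lem:disk} applied to $U_1$ makes it likely that $X$ crosses $\gamma_j$, and Lemma \ref{lem:fill} applied to $U_2$ makes it likely that $d(\gamma_j,\gamma_j')\ge3$. This proves the claim. The same argument, with $U_3$ in place of $U_1$ and the signs taken in $V_2$, shows that $F_j'$ fails with probability at most $\eta^2/4$, given the later blocks.

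Suppose $F_j$ and $F_j'$ hold, and let $\alpha\in X$ and $\beta\in wY$. By Fact \ref{fact:proj}(1), $\alpha$ crosses $\gamma_j'$. By Fact \ref{fact:proj}(3), $d_{\gamma_j'}(\alpha,\gamma_j)\le B$, and so $d_{\gamma'_j}(\alpha,\beta)\ge8B$. Symmetrically, $\beta$ crosses $\gamma_j$ and $d_{\gamma_j}(\alpha,\beta)\ge8B$. Thus the block is good.

If all blocks in $J$ are bad, then $J$ splits into a set where the $F_j$ fail and a set where the $F'_j$ fail. One of these has size at least $|J|/2$. Conditioning successively, forwards or backwards, bounds the probability by $2^{|J|}(\eta^2/4)^{|J|/2}=\eta^{|J|}$.
\end{proof}

From now on blocks are defined with these constants, and $g\ge g_0$.

\begin{lemma}\label{lem:progress}
If $w$ consists of $m$ blocks, then for all ends $X,Y$,
\[\Prob\big(d(X,wY)\le2\big)\le\eta^m\qquad\text{and}\qquad\Prob\big(d(X,wY)\le m/8-1\big)\le2^{1-m}.\]
\end{lemma}

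\begin{proof}
If block $j$ is good, every curve crosses $\gamma_j$ or $\gamma_j'$. By Fact \ref{fact:proj}(1), no curve can then miss both a member of $X$ and a member of $wY$. So the first bound follows from Lemma \ref{lem:blocks}.

Except with probability $2^m\eta^{m/2}\le2^{-m}$, at least $m/2$ blocks are good. Suppose that this holds and that some geodesic from $X$ to $wY$ has at most $m/8$ vertices. Using Fact \ref{fact:proj}(4), assign to each good $j$ a vertex that misses $\gamma_j$. Let $i_1$ be the first good index, and let $j_1$ be the last index with the same vertex. Let $i_2$ be the first good index after $j_1$, and continue in this way. We obtain at most $m/8$ disjoint intervals $[i_s,j_s]$ that cover the good indices and satisfy $d(\gamma_{i_s},\gamma_{j_s})\le2$. Their interiors contain at least $m/2-m/4=m/4$ indices.

There are at most $4^m$ families of disjoint intervals. For a fixed family, the events $d(\gamma_{i_s},\gamma_{j_s})\le2$ depend on disjoint sets of blocks. Condition on the end blocks of each interval, and apply the first bound to its interior blocks. The total probability is at most $4^m\eta^{m/4}=2^{-m}$.
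\end{proof}

A word of length $\ell\ge Cg^2$ can be cut into $m\ge c\ell/g^2$ blocks, with the leftover letters placed in the last $U_3$. Lemma \ref{lem:progress} with $X=Y=\mc D(H_0)$ gives the lower bound in Part 2. This completes the proof of Theorem \ref{thm:distance}.

\section{Mapping tori}\label{sec:tori}

\subsection{Part 1 of Theorem \ref{thm:tori}: translation length}
A class with $\tau>0$ has no periodic curve, so it is pseudo-Anosov. In view of Lemma \ref{lem:upper}, Part 1 follows from the next lemma.

\begin{lemma}\label{lem:tau}
Suppose that $w$ consists of $m$ blocks and that $h=\lfloor m/6\rfloor\ge32$. Then $\tau(w)\ge3(h/8-3)$ with probability at least $1-9h^22^{-h}$.
\end{lemma}

\begin{proof}
Repeat the word periodically, so that blocks are indexed by $\Z$ and $\gamma_{j+m}=w\gamma_j$. Put $I_n=\{2nh+1,\dots,2nh+h\}$ for $n=0,1,2$, and $I_{n+3}=I_n+m$. Consecutive intervals are separated by at least $h$ blocks.

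If $i\in I_{n-1}$ and $k\in I_{n+1}$, then $k-i<m$, so blocks $i,\dots,k$ are independent. Condition on blocks $i$ and $k$. By Lemma \ref{lem:blocks}, fewer than $h/3$ of the blocks in $I_n$ are bad for $(\gamma_i,\gamma_k)$, except with probability $2^h\eta^{h/3}\le2^{-h}$. By Lemma \ref{lem:progress}, $d(\gamma_i,\gamma_j)>h/8-1$ for given $i\in I_{n-1}$ and $j\in I_n$, except with probability $2^{1-h}$. Up to periodicity there are $3h^2$ pairs of each kind. So all of these statements hold with probability at least $1-9h^22^{-h}$.

On this event choose $j_n\in I_n$ uniformly and independently for $n=0,1,2$, and set $j_{n+3}=j_n+m$. For each $n$, block $j_n$ is bad for $(\gamma_{j_{n-1}},\gamma_{j_{n+1}})$ with probability less than $1/3$. Hence for some choice none is bad. The curves $\delta_n=\gamma_{j_n}$ then satisfy
\[\delta_{n+3}=w\delta_n,\qquad d(\delta_n,\delta_{n+1})>h/8-1,\qquad d_{\delta_n}(\delta_{n-1},\delta_{n+1})\ge8B.\]

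We show by induction that $\delta_0$ crosses $\delta_n$ and $d_{\delta_n}(\delta_0,\delta_{n+1})\ge7B$ for all $n\ge1$. This holds for $n=1$. If it holds for $n$, then Fact \ref{fact:proj}(1) and (3) show that $\delta_0$ crosses $\delta_{n+1}$ and $d_{\delta_{n+1}}(\delta_0,\delta_n)\le B$. The triangle inequality gives the statement for $n+1$.

By Fact \ref{fact:proj}(4), a geodesic from $\delta_0$ to $\delta_{n+1}$ passes within distance $1$ of $\delta_n$. So $d(\delta_0,\delta_{n+1})\ge d(\delta_0,\delta_n)+h/8-3$. Since $\delta_{3k}=w^k\delta_0$, the lemma follows.
\end{proof}

\subsection{Part 2 of Theorem \ref{thm:tori}: volume}
By Thurston's theorem, $W_{\ell,g}$ is hyperbolic when $w$ is pseudo-Anosov.

\begin{lemma}
If $W_{\ell,g}$ is hyperbolic, then $\vol(W_{\ell,g})\le C(\ell+g)$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ with at most $Cg$ triangles, in a pattern that repeats from handle to handle, so that each Lickorish twist is supported in an annulus made of boundedly many triangles. Let $z$ be the fundamental cycle. For $s\in S$, the cycle $z-s_*z$ is supported in such an annulus. There are finitely many local models, so it bounds a singular $3$-chain of norm at most $C$. By telescoping, $z-w_*z$ bounds a chain of norm at most $C\ell$. Together with the prism over $z$, this gives a fundamental cycle of $W_{\ell,g}$ of norm at most $C(\ell+g)$. Straighten its simplices, and recall that geodesic tetrahedra have bounded volume.
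\end{proof}

For the lower bound we use three standard results.

\begin{fact}\label{fact:hyp}
\leavevmode
\begin{enumerate}
\item There are absolute constants $\eps_0,V_0>0$ such that a closed orientable hyperbolic $3$-manifold with $k$ distinct primitive closed geodesics shorter than $\eps_0$ has volume at least $kV_0$.
\item The complement of a curve $\gamma$ in a fiber of the mapping torus of a pseudo-Anosov class $f$ is hyperbolic. The mapping tori of the classes $T_\gamma^kf$ are its Dehn fillings along slopes $\mu_k$, where $\mu_k$ and $\mu_{k'}$ have intersection number $|k-k'|$. In each of them the core of the filling is $\gamma$.
\item Suppose that a slope of a one-cusped hyperbolic $3$-manifold has length $\Lambda\ge8$ when the cusp torus is scaled to have area $1$. Then its filling is hyperbolic, and the core is isotopic to a geodesic of length at most $2\pi/(\Lambda^2-29)$.
\end{enumerate}
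\end{fact}

Part (1) follows from the Margulis lemma. For (2) see Long and Morton \cite[\S1]{LM}. Part (3) is the theorem of Hodgson and Kerckhoff \cite{HK}, with the length bound of \cite[\S6]{FPS}.

\begin{lemma}
For each $\eps>0$ there are $c_\eps,C_\eps>0$ such that if $\ell\ge C_\eps g^2$, then with probability at least $1-\eps$ the manifold $W_{\ell,g}$ is hyperbolic and has at least $c_\eps\ell$ primitive closed geodesics shorter than $\eps_0$.
\end{lemma}

\begin{proof}
We use test strings with a new parameter $N$, to be chosen in terms of $\eps$. Cut $w$ into $n=\lfloor\ell/(N|S|)\rfloor$ test strings and a remainder. Let $\gamma_{ij}$ be the $i$th curve of the $j$th string. Call $(i,j)$ \emph{quiet} if that string is $i$-quiet. Call it \emph{short} if $w$ is pseudo-Anosov and $\gamma_{ij}$, placed in a fiber, is homotopic to a primitive geodesic shorter than $\eps_0$.

\emph{Many pairs are short.} Fix a quiet pair and condition as in Lemma \ref{lem:twist}, so that $w=T_\gamma^kw^0$ with $\gamma=\gamma_{ij}$. Suppose that some value of $k$ gives a pseudo-Anosov class. Then Fact \ref{fact:hyp}(2) applies. On a flat torus of area $1$, the lengths $\Lambda_k$ of the slopes $\mu_k$ satisfy $\Lambda_k\Lambda_{k'}\ge|k-k'|$. So for any $\Lambda$, at most $\Lambda^2+1$ values of $k$ have $\Lambda_k\le\Lambda$. By Fact \ref{fact:hyp}(3), the probability that $w$ is pseudo-Anosov and the pair is not short is therefore at most $C/\sqrt N$. This bound is trivial if no value of $k$ gives a pseudo-Anosov class.

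Choose $N$ so that, by Markov's inequality, the event that $w$ is pseudo-Anosov and more than half of the quiet pairs are not short has probability at most $\eps/4$. The number of quiet pairs is a sum of $n$ independent variables with values in $[0,g]$ and means at least $\theta g$. If $C_\eps$ is large, it is at least $\theta gn/2$ with probability at least $1-\eps/4$. Also, the conclusions of Theorem \ref{thm:tori}(1) and Lemma \ref{lem:upper} both hold with probability at least $1-\eps/4$. Outside these three exceptional events there are at least $\theta gn/4$ short pairs.

\emph{They give many distinct curves.} Let $P$ count the ordered pairs $((i,j),(i',j'))$ with $\gamma_{ij}=\gamma_{i'j'}$. For given $j,j'$ with $j'-j=t\ge0$, the expected contribution is
\[p_t=\sum_{i,i'}\Prob(w_sa_{i'}=a_i),\qquad s=tN|S|.\]
Apply Lemma \ref{lem:gap} with $Q=\Z/2$ to the indicator of $\{[a_1],\dots,[a_g]\}$. This gives
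\[p_t\le\frac{g^2}{4^g-1}+ge^{-ct},\]
which we use for $t\le g^3$. For larger $t$, note that $w_sa_{i'}=a_i$ forces $d(a_1,w_sa_1)\le2$, so that $p_t\le Cge^{-ct/g}$ by Lemma \ref{lem:progress}. Hence $\sum_tp_t\le Cg$ and $\Ex(P)\le Cgn$. With probability at least $1-\eps/4$ we have $P\le4Cgn/\eps$. By the Cauchy--Schwarz inequality, the number of distinct curves coming from short pairs is then at least
\[(\theta gn/4)^2/P\ge c_\eps\ell .\]

\emph{The curves give many distinct geodesics.} Two curves $\gamma,\gamma'$ in the fiber are freely homotopic in $W_{\ell,g}$, ignoring orientation, exactly when $\gamma'=w^k\gamma$ for some $k$. By Lemma \ref{lem:upper}, every $\gamma_{ij}$ is within distance $2r+1$ of $a_1$, where $r=\lceil8\ell/g^2\rceil$. So for two of our curves,
\[|k|\,\tau(w)\le d(\gamma,w^k\gamma)\le4r+2.\]
Since $\tau(w)\ge c\ell/g^2$, the exponent $k$ is bounded by an absolute constant. Each geodesic therefore arises from boundedly many of the curves.
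\end{proof}

Fact \ref{fact:hyp}(1) now gives the lower bound on the volume, and Theorem \ref{thm:tori} is proved.

\end{document}
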